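\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Equidistribution from every point]{Exponential equidistribution from every point and quenched limit theorems for typical random Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random dynamical systems, Hamiltonian diffeomorphisms, equidistribution, quenched limit theorems, mixing of all orders.}

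\begin{abstract}
We study i.i.d.\ compositions of two, or finitely many, Hamiltonian, symplectic or volume preserving diffeomorphisms of a closed manifold. For a $C^r$ dense set of such systems, where $r$ is any finite order, the walk equidistributes exponentially fast from every initial point, and so does every configuration of distinct points. No hyperbolicity is assumed, and the dimension is arbitrary. Consequently every initial distribution of finite energy, such as arc length on a curve, almost surely equidistributes exponentially fast and satisfies the quenched central limit theorem. For a $C^\infty$ generic pair, volume is the only stationary measure.
\end{abstract}
\maketitle

\part{Results}

\section{Introduction}

A Hamiltonian diffeomorphism can be robustly non-ergodic, because KAM tori survive perturbation. A little randomness is expected to remove this obstruction. In the most economical model, one fixes two maps and tosses a coin at each step to choose between them. The transition operator then has no smoothing effect, and after $n$ steps a point has at most $2^n$ possible positions.

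Auer \cite{Au} proposed quenched mixing of all orders as a route to the quenched central limit theorem (CLT) and Poisson limit theorem (PLT) for invertible random systems. His theorems assume this mixing and draw the initial point from the invariant fibre measure. Two questions remain. How common is such behaviour among invertible systems? Does it persist when the initial condition is deterministic, or is concentrated on a curve? We answer both for i.i.d.\ compositions of finitely many conservative maps.

For stochastic flows, Dolgopyat, Kaloshin and Koralov \cite{DKK} treated all initial measures of finite energy. Their argument, like later ones for random shears \cite{BCG}, uses noise with a density. For atomic noise, the existing theory starts from expansion on average. On surfaces this hypothesis gives the classification of stationary measures \cite{BRH}, equidistribution of orbits \cite{Ch}, and exponential equidistribution of curves \cite{DD1}. In higher dimension, coexpansion on average gives an essential spectral gap \cite{DD2} and ergodicity \cite{DDZ}. Stationary measures are classified in \cite{BEFRH} under expansion in all dimensions and non-vanishing exponents. B\'enard and Zhang \cite{BZ} prove equidistribution near the conservative regime, again under expansion hypotheses.

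Expansion on average is dense if the number of maps may grow \cite{Po,ES}. For a fixed number of maps, Dolgopyat and Krikorian \cite{DK} conjectured that stable ergodicity is open and dense; see also \cite{DD1,DD2}. On surfaces, generic transitivity \cite{KN} and generic positivity of the integrated exponent \cite{OP} are known. Our results go beyond these works in two ways.

\textbf{(A) Every initial condition.} A spectral gap controls densities. As noted in \cite{DD2}, it does not reach measures as singular as arc length, and it leaves room for finite orbits and fractal stationary measures. Theorem \ref{main} gives an exponential rate for every Dirac mass, with no exceptional points and no Diophantine condition on the point. It does the same for the motion of any number of points. This is a nonlinear counterpart of effective equidistribution on the torus \cite{BFLM}.

\textbf{(B) Hamiltonian systems.} We work inside the Hamiltonian and symplectic groups, in every dimension, as well as in the volume preserving group. In the symplectic setting, the classification of stationary measures is stated as a conjecture in \cite{BEFRH}. We bypass classification and assume no expansion.

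The main idea is that atomic noise can be made to imitate continuous noise. We perturb the maps randomly in many small balls. A typical word passes through some ball exactly once, and it then receives a continuous kick of its own. We prove this with an exponentially small exceptional probability, and we turn it into a decoupling estimate that holds at all points simultaneously. The proof needs an $L^2$ spectral gap on an open dense set, which we establish on the way (Proposition \ref{gap}). In the volume preserving case, that step contains the statement conjectured in \cite{DK}.

Several ingredients have precedents. Random perturbation at the scale of closest returns goes back to Kaloshin and Hunt \cite{KH}. Elements close to the identity are used as in \cite{Gh,BG}, and the passage from almost full dimension to equidistribution follows \cite{BG,BFLM}. The microlocal route to the gap is that of \cite{DD2}. Quenched statements are deduced from the two-point motion as in \cite{DKK,DD3}.

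\textbf{Future directions.} We obtain the exponential pointwise rate for almost every perturbation of finite smoothness. We do not prove that it holds on an open set, or on a dense set of $C^\infty$ tuples. In class $C^\infty$ we prove only the qualitative Corollary \ref{generic}. Driving systems other than Bernoulli shifts are not considered.

Sections \ref{setting}--\ref{examples} contain the statements. Sections \ref{pert}--\ref{decsec} develop the perturbation method, Section \ref{gapsec} proves the spectral gap, and Sections \ref{mainproof} and \ref{qproof} complete the proofs.

\section{Setting and notation}\label{setting}

Let $M$ be a closed connected manifold of dimension $d\ge2$. We treat three cases together. In the first two, $M$ is symplectic, $\D$ is the group of $C^\infty$ Hamiltonian diffeomorphisms or of $C^\infty$ symplectomorphisms, and $G$ is the linear symplectic group of $\R^d$. In the third, $M$ has a volume form, $\D$ is the group of $C^\infty$ diffeomorphisms preserving it, and $G=\mathrm{SL}_d(\R)$. Let $\mu$ be the normalised volume. Let $\D_r$ be the closure of $\D$ in $\mathrm{Diff}^r(M)$, with $\D_\infty=\D$.

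Fix a compatible Riemannian metric. At each $z\in M$, fix a chart centred at $z$ in which the form is standard and whose derivative at $z$ is an isometry. The sizes and derivatives of these charts are taken uniform in $z$.

Fix $m\ge2$ and a probability vector $(p_1,\dots,p_m)$ with positive entries, and put $\pi=\max p_i<1$. The driving system is the Bernoulli shift $(\Omega,\P,\sigma)$ with these weights. A tuple $f=(f_1,\dots,f_m)$ defines
\[
T^n_\omega=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}.
\]
We use the following conventions.
\begin{itemize}
\item For a word $w=w_1\cdots w_n$, put $f_w=f_{w_n}\circ\dots\circ f_{w_1}$ and $p_w=\prod_s p_{w_s}$. We also write $f_g$ for the action of an element $g$ of the free group $F_m$.
\item Maps act diagonally on $M^q$, and $P_q\Phi=\sum_ip_i\,\Phi\circ f_i$. We write $P=P_1$.
\item For $\bx=(x^1,\dots,x^q)$, put $\Delta(\bx)=\min(1,\min_{i\ne j}\dist(x^i,x^j))$. If $q=1$, then $\Delta=1$.
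\item $Y$ is the projectivised cotangent bundle, and $f_{w*}=(Df_w^{*})^{-1}$ is the action on covectors.
\item The norm $\|\cdot\|_{\Lip}$ includes the supremum norm.
\end{itemize}

\section{Equidistribution from every point}

We call $f$ \emph{exponentially equidistributing} if for every $q\ge1$ there are $C,\gamma>0$ such that
\begin{equation}\label{EE}
\Big|P_q^n\Phi(\bx)-\int\Phi\dd\mu^{q}\Big|\le \frac{Ce^{-\gamma n}}{\Delta(\bx)}\,\|\Phi\|_{\Lip}
\end{equation}
for all $n\ge0$, all Lipschitz $\Phi$, and all $\bx\in M^q$ with distinct coordinates.

\begin{theorem}\label{main}
There is an open set $\U\subset\D_1^m$ such that $\U\cap\D^m$ is dense in $\D^m$ and the following holds. Let $f^0\in\U\cap\D^m$ and let $r\geq 1$ be an integer. Then almost every sufficiently small random $C^r$ perturbation of $f^0$, in the sense of Section \ref{pert}, is exponentially equidistributing. In particular, exponentially equidistributing tuples are dense in $\D_r^m$.
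\end{theorem}

\begin{corollary}\label{generic}
Let $1\le r\le\infty$. For a residual set of tuples in $\D_r^m$ and every $q\ge1$, the measure $\mu^q$ is the only stationary probability on the space of $q$ distinct points, and every orbit in this space is dense. Moreover, $P^n\phi\to\int\phi\dd\mu$ uniformly for every continuous $\phi$.
\end{corollary}

\section{The Central Limit Theorem (CLT)}

A probability measure $\nu$ has \emph{finite energy} if $\iint\dist(x,y)^{-\alpha}\dd\nu\dd\nu<\infty$ for some $\alpha>0$. Examples are normalised volume on a compact submanifold of positive dimension, and Frostman measures on Cantor sets.

\begin{theorem}\label{clt}
Let $f$ be exponentially equidistributing and let $\nu$ have finite energy.
\begin{itemize}
\item[(a)] There is $\gamma>0$ such that, for $\P$-a.e.\ $\omega$, all $n$ and all Lipschitz $\phi$,
\[
\Big|\int\phi\circ T_\omega^n\dd\nu-\int\phi\dd\mu\Big|\le C(\omega)e^{-\gamma n}\|\phi\|_{\Lip}.
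\]
\item[(b)] Let $\phi$ be real and H\"older with $\int\phi\dd\mu=0$. For $\P$-a.e.\ $\omega$, the law under $\nu$ of $N^{-1/2}\sum_{n<N}\phi\circ T^n_\omega$ converges to $\mathcal N(0,\sigma_\phi^2)$, where
\[
\sigma_\phi^2=\int\phi^2\dd\mu+2\sum_{n\ge1}\int\phi\,P^n\phi\dd\mu.
\]
\end{itemize}
\end{theorem}

Some hypothesis on $\nu$ is needed, since $T_\omega^n$ maps a Dirac mass to a Dirac mass.

\section{Mixing of all orders and the Poisson Limit Theorem (PLT)}

\begin{theorem}\label{mem}
Let $f\in\U$, $q\ge2$ and $\kappa\in(0,1]$. There are $\gamma>0$ and a threshold $N^*$ with $\P(N^*>n)\le Ce^{-\gamma n}$ such that, for $\P$-a.e.\ $\omega$ and all $\phi_j\in C^\kappa$,
\[
\Big|\int\prod_{j<q}\phi_j\circ T_\omega^{k_j}\dd\mu-\prod_{j<q}\int\phi_j\dd\mu\Big|\le e^{-\gamma\min_j(k_{j+1}-k_j)}\prod_{j<q}\|\phi_j\|_{C^\kappa}
\]
whenever $k_0=0$ and $k_{j+1}-k_j\ge N^*(\sigma^{k_j}\omega)$ for all $j$. For the perturbations in Theorem \ref{main}, almost surely $\mu(\mathrm{Fix}\,f_u)=0$ for every nonempty word $u$.
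\end{theorem}

After increasing $N^*$ by a constant, the exponential factor may be replaced by $\exp(-\min_j(k_{j+1}-k_j)^{1/2})$, which does not depend on $q$. This is the stretched exponential mixing of all orders assumed in \cite{Au}, with an integrable threshold. The last assertion is the aperiodicity condition used there. Hence these systems satisfy the hypotheses of the quenched CLT and PLT of \cite{Au}.

\section{Examples}\label{examples}

\begin{example}
Let $g$ be the time-one map of a completely integrable Hamiltonian. By Theorem \ref{main}, there are exponentially equidistributing pairs of Hamiltonian maps arbitrarily $C^r$ close to $(g,g)$. Either map may keep many KAM tori. Nevertheless, \eqref{EE} applied to a bump function shows that every point can be sent into every ball of radius $\eps\leq 1/2$ by a word of length at most $C\log(1/\eps)$. Counting words shows that this order is optimal.
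\end{example}

\part{Proofs}

\section{Random perturbations}\label{pert}

Fix an arbitrary $f^0\in\D^m$ and an integer $k\ge\max(r,4)$. Put $\mathfrak g=\R^d\oplus\mathrm{Lie}(G)$ and $D=\dim\mathfrak g$. For $a=(b,L)\in\mathfrak g$, choose a smooth vector field $V_a$ on $\R^d$, linear in $a$, supported in $B_6(0)$ and equal to $b+Ly$ on $B_5(0)$. We take it Hamiltonian in the symplectic cases and divergence free otherwise. To construct it, cut off a Hamiltonian or a primitive of the flux form.

Fix an integer $K$, large in terms of $d$ and $k$, and a small $\eta_0$. A \emph{scale} is a number $\eta=2^{-j}\le\eta_0$. For each scale, choose a maximal $\eta$-separated set $Z_\eta\subset M$. A \emph{bump} of scale $\eta$ is a pair $\beta=(i,z)$ with $1\le i\le m$ and $z\in Z_\eta$. The bumps carry independent \emph{parameters} $a_\beta$, uniform on the closed unit ball of $\mathfrak g$. Let $\varphi_\beta$ be the time-$\eta^K$ map of the field $\eta V_{a_\beta}(y/\eta)$ in the chart at $z$. List the bumps with first coordinate $i$ in order of non-increasing scale, and set
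\[
f_i=\lim_{n\to\infty} f^0_i\circ\varphi_{\beta_1}\circ\dots\circ\varphi_{\beta_n}.
\]
We have $\|\varphi_\beta-\mathrm{id}\|_{C^l}\le C\eta^{K+1-l}$ for $l\le k+1$, and there are $O(\eta^{-d})$ bumps of scale $\eta$. So the limit exists in $C^k$, uniformly in the parameters, and tends to $f^0_i$ as $\eta_0\to0$. Its finite truncations belong to $\D$.

Choose $\Lambda\ge1$ with $m\le e^\Lambda$ and $\|Df_i^{\pm1}\|\le e^\Lambda$ for all parameter values. Until the end of Section \ref{mainproof}, ``almost surely'' refers to the parameters. The events considered are analytic sets, hence measurable. Conditional probabilities are bounded for each fixed value of the other parameters, so no measurable selection is needed.

The bundle of $G$-frames carries a measure that equals Lebesgue times Haar measure in each chart. It is preserved by $\D_1$. For small $\eta$ we have:
\begin{itemize}
\item[(P1)] Changing all parameters of scale $\eta$ changes $f_i^{\pm1}$ by at most $C\eta^{K-d-2}$ in $C^3$.
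\item[(P2)] The parameter of a bump $(i,z)$ of scale $\eta$ affects only $f_i$, and only in $B_{8\eta}(z)$.
\item[(P3)] Let $x\in B_{2\eta}(z)$, and fix all parameters except that of $(i,z)$. Then the image under $f_i$ of $x$, of a frame at $x$, or of a point of $Y$ over $x$, has density at most
\[
\Theta=C\eta^{-KD-d}.
\]
\end{itemize}
Indeed, $f_i=F\circ\varphi_\beta\circ F'$, where $F'$ moves points by $o(\eta)$. Near $F'(x)$, the map $\varphi_\beta$ is the affine map $\exp(\eta^K(\eta b,L))$. Its action on a frame, as a function of $a$, is injective with Jacobian comparable to $\eta^{KD+d}$, because $G$ is unimodular. For $M$ and $Y$, project from a compact set of frames, using that $G$ is transitive on lines of covectors. On $Y$ we use any fixed smooth measure.

A word $w$ is \emph{tame} at $x$ if $|w|\le\eta^{-1}$ and $\|Df_u(x)^{\pm1}\|\le\eta^{-1}$ for all prefixes $u$. Words of length at most $|\log\eta|/\Lambda$ are always tame.

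\begin{lemma}\label{tame}
Fix the parameters of all scales other than $\eta$. Suppose $w$ is tame at $x$ for one value of the remaining parameters. For this value and a prefix $u$, let $x_u=f_ux$ and $A_u=Df_u(x)$. Then for all values, in the charts at $x$ and $x_u$,
\[
f_u(\eta^5y)=\eta^5A_uH_u(y)\qquad(|y|\le2),
\]
where $\|H_u-\mathrm{id}\|_{C^4}\le C\eta$, and $H_u$ varies by at most $C\eta^{K-d-9}$ in $C^3$.
\end{lemma}
\begin{proof}
Index the prefixes by their length, and put $G_s(y)=\eta^{-5}A_s^{-1}f_{w_s}(\eta^5A_{s-1}y)$ for $|y|\le3$. Its derivatives of orders $2$ to $4$ are $O(\eta^2)$. For the given parameter value it has the same $1$-jet at $0$ as the identity. By (P1), it varies by $O(\eta^{K-d-8})$ in $C^3$. Now compose at most $\eta^{-1}$ of these maps.
\end{proof}

The \emph{path} of a word $w$ from $\bx\in M^q$ consists of the points $x^i_s=f_{w_1\cdots w_s}x^i$. A time $s$ is \emph{isolated} at scale $\eta$ if $\dist(x^i_s,x^j_{s'})>20\eta$ for all $i,j$ and all $s'\ne s$.

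Let $q=1$. The \emph{pattern} of $w$ is the set of non-isolated times $s<|w|$, together with the letters $w_{s+1}$ at those times. Fix $\eps_0>0$ so small that words of length $n$ with at most $\eps_0n$ non-isolated times have at most $\pi^{-n/2}$ possible patterns.

Words $w^0,\dots,w^t$ of equal length form a \emph{comb with $t$ teeth} at $x$ if there are times $s_1>\dots>s_t$ such that $w^l$ first differs from $w^0$ in letter $s_l+1$, and $s_l$ is isolated for each of $w^0,\dots,w^l$.

\begin{lemma}\label{comb}
\begin{itemize}
\item[(a)] A set of more than $m^{t-1}$ words of equal length and pattern contains a comb with $t$ teeth.
\item[(b)] Fix the parameters of all scales other than $\eta$. Suppose that, for one value of the remaining parameters, $w^0,\dots,w^t$ is a comb of tame words at $x$. Then there are distinct bumps $\beta_1,\dots,\beta_t$ of scale $\eta$ with two properties. First, $f_{w^l}|_{B_{\eta^5}(x)}$ does not depend on $a_{\beta_j}$ for $j>l$. Second, when only $a_{\beta_l}$ varies, the image under $f_{w^l}$ of $x$, or of a frame at $x$, has density at most $\Theta$.
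\end{itemize}
\end{lemma}
\begin{proof}
(a) Consider the first position at which the words do not all agree. The time preceding it is isolated for all of them, since they have the same pattern. The most frequent letter at this position is shared by more than $m^{t-2}$ words. Apply induction to these words, and take $w^t$ with a different letter.

(b) The words $w^0,\dots,w^l$ occupy a common point at time $s_l$. Choose $z_l\in Z_\eta$ within $\eta$ of it, and put $\beta_l=(w^l_{s_l+1},z_l)$. By Lemma \ref{tame}, the successive images of $B_{\eta^5}(x)$ stay within $C\eta^4$ of the original paths, for all parameter values. By isolation, the words $w^0,\dots,w^l$ meet $B_{8\eta}(z_l)$ only at time $s_l$. At that time only $w^l$ uses the letter of $\beta_l$. Now apply (P2) and (P3), noting that the rest of $w^l$ preserves the measures.
\end{proof}

\section{Recurrence estimates}\label{rec}

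In this section $A$ is a large constant depending on $d$ and $K$.

\begin{lemma}\label{cyclic}
Almost surely, for all large $J$ and all $x\in M$, the elements $g\in F_m$ with $|g|\le J$ and $\dist(f_gx,x)\le\exp(-e^{J^3})$ lie in one cyclic subgroup.
\end{lemma}
\begin{proof}
(i) Consider a connected directed graph with at most $2J+1$ vertices and edges labelled by generators. Assume it is \emph{folded}, meaning that no two edges with the same label share a source or a target. Fix a root, a spanning tree, and two edges outside the tree. A point $x$ placed at the root determines a point at each vertex, by following the tree.

For a scale $\eta\le e^{-J^2}$, call $x$ exceptional if these points are $20\eta$-separated and each of the two extra edges sends its source to within $\eta^{A-2}$ of its target.

Fix the parameters of the other scales. Among the points $x$ for which the separation holds for some value of the remaining parameters, take a maximal $\eta^A$-separated set. For $x$ in this set, the vertices move by less than $\eta^2$ as the parameters vary. By (P2), each extra edge has a bump that affects neither the tree nor the other extra edge. By (P3), both edges close up to within $\eta^{A-3}$ with probability at most $(C\Theta\eta^{(A-3)d})^2$.

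There are fewer than $\eta^{-1}$ choices of the graph data. So an exceptional point exists with probability at most $C\eta^{-1-Ad}\Theta^2\eta^{2(A-3)d}\le\eta$. By the Borel--Cantelli lemma, almost surely there is none at small scales.

(ii) Suppose that two elements $g_1,g_2$ as in the statement do not commute. Their paths from $x$ contain at most $2J+1$ points. Start from a scale comparable to $e^{-J^2}$ and raise it repeatedly to the power $2A$. Within $(2J+1)^2$ steps we reach a scale $\eta$ such that no mutual distance of these points lies in $(\eta^A,21\eta]$. For large $J$, we have $\eta^A\ge\exp(-e^{J^3})$.

Identify points at distance at most $\eta^A$, and keep the labelled edges of the paths. The gap in the distances makes this an equivalence relation and makes the quotient graph folded. Both $g_1$ and $g_2$ label closed paths, so the graph has at least two independent cycles. Realise a spanning tree exactly, starting from $x$. Each vertex is then within $e^{3\Lambda J}\eta^A\le\eta^{A-1}$ of its class. Thus $x$ is exceptional, contradicting (i).

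Finally, pairwise commuting elements of a free group lie in a cyclic subgroup.
\end{proof}

\begin{lemma}\label{collision}
Almost surely, for all small scales $\eta$, there is no point with a comb of two teeth and length at most $|\log\eta|/\Lambda$ whose three endpoints lie in a closed ball of radius $\eta^A$.
\end{lemma}
\begin{proof}
There are $O(\eta^{-3})$ triples of such words. Fix one, and fix the parameters of the other scales. Among the points at which the triple is a comb for some parameter value, take a maximal $\eta^{A+1}$-separated set. The words are $\eta^{-1}$-Lipschitz. So a violation gives a point of this set whose three endpoints are within $4\eta^A$ of each other. By Lemma \ref{comb}(b), the total probability is at most $C\eta^{-3-(A+1)d}(\Theta\eta^{Ad})^2\le\eta$. Apply the Borel--Cantelli lemma.
\end{proof}

For real $\eta>0$, call a time $s$ an \emph{$\eta$-repeat} if $\dist(x^i_s,x^j_{s'})\le\eta$ for some $i,j$ and some $s'<s$. Put
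\begin{align*}
Q(n,\eta)&=\sup_{x,y}\P\big(\dist(T^n_\omega x,y)\le\eta\big),\\
R(n,\eta,\eps)&=\sup_{\bx\in M^q}\P(\text{the path of length $n$ has more than $\eps n$ $\eta$-repeats}).
\end{align*}
The Markov property shows that $Q$ is non-increasing in $n$. Also,
\begin{equation}\label{isol}
\#\{\text{non-isolated times at scale }\eta\}\le(q+1)\,\#\{40\eta\text{-repeats}\}.
\end{equation}
Indeed, a non-isolated time that is not a repeat has a point within $20\eta$ of some later point $x^j_{s'}$, and then $s'$ is a repeat. Two times that are not repeats cannot use the same pair $(s',j)$.

\begin{proposition}\label{LD}
For every $q\ge1$ and $\eps>0$ there is a non-random $c>0$ such that almost surely, for all large $n$ and small $\eta$,
\[
Q(n,\eta)\le e^{-c\min(n,|\log\eta|)},\qquad R(n,\eta,\eps)\le e^{-cn}\quad\text{if }n\le|\log\eta|^2 .
\]
\end{proposition}
\begin{proof}
Say that a quantity \emph{decays up to $N(\eta)$} if, for every $q$ and $\eps$, it is at most $e^{-cn}$ for small $\eta$ and large $n\le N(\eta)$, with a non-random $c=c(q,\eps)>0$.

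(i) \emph{Both $Q$ and $R$ decay up to $(\log|\log\eta|)^{1/4}$.} In this range, Lemma \ref{cyclic} applies with $J=4n$ to displacements of size at most $2e^{3\Lambda n}\eta$. A cyclic subgroup contains at most $8n+1$ elements of length at most $4n$. If two words of length $j\le n$ send $x$ to within $\eta$ of $y$, their quotient almost fixes $x$. Hence $Q(j,\eta)\le(8n+1)\pi^j$.

Next fix $x,y$ and a nonempty word $u$. We claim that at most $(8n+1)^2$ words $w$ of a given length, with $|w|+|u|\le n$, satisfy
\begin{equation}\label{conj}
\dist(f_uf_wx,f_wy)\le\eta .
\end{equation}
The element $g\in F_m$ representing $f_w^{-1}f_uf_w$ sends $x$ to within $e^{\Lambda n}\eta$ of $y$. The quotient of two such elements almost fixes $x$, so there are at most $8n+1$ possible $g$. Each $g$ determines $w$ up to the centraliser of $u$, which is cyclic. This proves the claim.

Consider a repeat at a time $s\ge\eps n$, with lag $j=s-s'$. If $j\ge s/2$, condition on the first $s'$ letters and use the bound on $Q$. Otherwise, condition on the last $j$ letters and use the claim. The probability of any such repeat is at most $q^2n^2(8n+1)^2\pi^{\eps n/2}$.

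(ii) \emph{If $Q$ and $R$ decay up to $N$, where $N(\eta)\to\infty$ as $\eta\to0$, then $R$ decays up to $\exp(N^{9/10})$.} Divide the times into blocks of length $b=\lfloor\min(\eps n,N)\rfloor$, leaving at most $\eps n$ times over. Call a block bad in either of two cases: it has more than $\eps b$ repeats within itself, or after its first $\eps b$ steps it comes within $\eta$ of a point visited before the block.

Given the past, a block is bad with probability at most
\[
R(b,\eta,\eps)+q^2nb\,Q(\lceil\eps b\rceil,\eta)\le e^{-c'b}.
\]
So the probability of at least $\eps n/b$ bad blocks is at most $2^{n/b}e^{-c'\eps n}$. A good block has at most $3\eps b$ repeats. Therefore $R(n,\eta,5\eps)\le e^{-c''n}$.

(iii) \emph{For a small scale $\eta$, for $n\le|\log\eta|/\Lambda$ and $q=1$,}
\[
Q(n,\eta^A)\le R(n,40\eta,\eps_0/2)+m\pi^{n/2}.
\]
By \eqref{isol}, the words not counted in the first term have at most $\pi^{-n/2}$ patterns. By Lemmas \ref{comb}(a) and \ref{collision}, at most $m$ words of each pattern end in a given ball of radius $\eta^A$. Each word has weight at most $\pi^n$.

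(iv) Applying (ii) and (iii) to (i), we find that both quantities decay up to $(\log|\log\eta|)^2$. A second application of (ii) shows that $R$ decays up to $|\log\eta|^2$. By (iii), $Q$ then decays up to $|\log\eta|/(2A\Lambda)$. Monotonicity of $Q$ in $n$ completes the proof.
\end{proof}

\section{Decoupling}\label{decsec}

Let $X=M^q$, or let $X=Y$ and $q=1$. A point $\zeta\in X$ has a base configuration in $M^q$, to which $\Delta$ and paths refer. Fix $\eps\in(0,1]$. For each large $n$, let $\eta$ be the scale in $(e^{-\eps n}/2,e^{-\eps n}]$, and put $\ell=\lfloor\eps n/(8\Lambda)\rfloor$.

A \emph{test of size $\tau>0$} at time $n$ consists of functions $g_w,g'_v:X\to[0,1]$, indexed by words, with $|w|=n$. They may depend on the tuple. For all parameter values we require:
\begin{itemize}
\item $g_w$ is $e^{Cn}$-Lipschitz;
\item $g_{uv}(\zeta)\le g'_v(f_u\zeta)$ whenever $\ell<|u|\le2\ell+1$;
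\item $g'_v(\zeta)$ depends only on the $1$-jets of the $f_i$ along the path of $v$ from $\zeta$;
\item $\sum_{|v|=j}p_v\int g'_v\,\rho\le\tau$ for all probability densities $\rho\le\Theta^q$ and all $n-2\ell-1\le j<n-\ell$.
\end{itemize}

\begin{proposition}\label{dec}
There is $c=c(\eps,q)>0$ with the following property. Let $\eps'>0$, and for each $n$ let at most $e^{Cn}$ tests of size $\tau_n$ be given. Then almost surely, for all large $n$, all these tests, and all $\zeta$ with $\Delta(\zeta)\ge\eta^{1/2}$,
\[
\sum_{|w|=n}p_wg_w(\zeta)\le e^{\eps'n}\tau_n+e^{-cn}.
\]
\end{proposition}
\begin{proof}
Fix a test, a point $\zeta$ and an integer $t$. Consider pairs $(w^l,s_l)$, $1\le l\le t$, with $|w^l|=n$ and $\ell\le s_l\le2\ell$. Call them \emph{admissible} if, for each $l$, the time $s_l$ is isolated for $w^l$, and the $q$ points of its path at that time are more than $20\eta$ from the paths of $w^1,\dots,w^{l-1}$. These $q$ points are also $20\eta$-separated from each other, since $e^{-2\Lambda\ell}\eta^{1/2}\ge\eta^{3/4}$. Put
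\[
Z=\sum_{\text{admissible}}\ \prod_{l\le t}p_{w^l}g_{w^l}(\zeta).
\]

(i) \emph{The expectation of $Z$ over the parameters is at most $((\ell+1)\tau_n)^t$.} Write $w^l=u^lv^l$ with $|u^l|=s_l+1$. Fix the prefixes $u^l$ and the parameters of the other scales. We may assume that the prefixes have an admissible completion for some value of the parameters of scale $\eta$.

For this value, choose a set $\mathcal B_l$ of $q$ bumps, belonging to the last letter of $u^l$ and centred within $\eta$ of the $q$ points at time $s_l$. By (P1), the paths of the prefixes move by less than $\eta^2$ as the parameters vary. So the sets $\mathcal B_l$ are disjoint. Fix all parameters outside them. By (P2) and (P3), the point $\zeta_l=f_{u^l}\zeta$ does not depend on $\mathcal B_j$ for $j>l$. It has density at most $\Theta^q$ when only the parameters of $\mathcal B_l$ vary.

Let $f^{(l)}$ be the tuple obtained by setting the parameters of $\mathcal B_l,\dots,\mathcal B_t$ to zero. Whenever the pairs are admissible, the path of $v^l$ from $\zeta_l$ stays more than $18\eta$ from the centres of these bumps. Therefore $g'_{v^l}(\zeta_l)$ can be computed using $f^{(l)}$.

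After this replacement, drop the admissibility condition and sum over the tails $v^l$. The $l$th factor now depends only on $\mathcal B_1,\dots,\mathcal B_l$, and it depends on $\mathcal B_l$ only through $\zeta_l$. Integrate successively over $\mathcal B_t,\dots,\mathcal B_1$. Each integration contributes at most $\tau_n$. Summing over the prefixes and their lengths proves (i).

(ii) \emph{Almost surely, for large $n$, uniformly in $\zeta$ and in the test,}
\[
Z\ge\Big(\sum_wp_wg_w(\zeta)-e^{-2cn}\Big)_+^t .
\]
Suppose $l-1$ pairs have been chosen. Apply Proposition \ref{LD} and \eqref{isol}, with a proportion of repeats small compared to $\ell/n$. Outside a set of exponentially small weight, the next word has fewer than $\ell$ non-isolated times. It therefore has an isolated time in $[\ell,2\ell]$.

The words that come within $20\eta$ of the earlier paths during $[\ell,2\ell]$ have weight at most $tq^2(n+1)^2Q(\ell,20\eta)$. So the words that cannot be added have weight at most $e^{-2cn}$ for large $n$, where $c$ does not depend on $t$. Summing one word at a time proves (ii).

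(iii) By Markov's inequality, $Z>(e^{\eps'n}\tau_n)^t$ has probability at most $((\ell+1)e^{-\eps'n})^t$. By the Lipschitz bound, it suffices to treat an exponentially fine net of points $\zeta$. This gives at most $e^{C'n}$ pairs of a point and a test, with $C'$ independent of $t$. Choose $t>C'/\eps'$ and apply the Borel--Cantelli lemma.
\end{proof}

\section{The spectral gap}\label{gapsec}

\subsection{Invariant measures on $Y$}

Let $\mathcal V\subset\D_1^m$ be the set of tuples with no common invariant probability measure on $Y$. This set is open, by weak compactness.

\begin{proposition}\label{noinv}
The set $\mathcal V\cap\D^m$ is dense in $\D^m$.
\end{proposition}
\begin{proof}
For a common invariant probability $\hat\nu$ on $Y$, put
\[
\chi(\hat\nu)=\sum_ip_i\int\log\frac{|f_{i*}\xi|}{|\xi|}\dd\hat\nu .
\]
The condition that $\chi>0$ for all such measures is $C^1$ open. We show that it holds almost surely, for every $f^0$ and $k$. Passing to truncations, it then holds on an open dense subset of $\D^m$. The same is true of the corresponding condition for $(f_1^{-1},\dots,f_m^{-1})$. Inversion changes the sign of $\chi$, so tuples satisfying both conditions belong to $\mathcal V$.

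We may take $\hat\nu$ ergodic. Let $\nu$ be its projection to $M$, and let $\lambda\ge0$ be the top Lyapunov exponent of the cotangent cocycle over $\nu$. Step (i) shows that $\chi=\lambda$. Steps (ii)--(iv) show that $\lambda>0$.

(i) Fix a rational $\theta>0$, and consider
\[
g_w(x,[\xi])=\Big(1-e^{\theta n}\frac{|f_{w*}\xi|}{\|f_{w*}(x)\|\,|\xi|}\Big)_+ .
\]
Let $g'_v$ be the indicator of the set where the corresponding quotient for $v$ is at most $e^{-\theta n+2\Lambda(2\ell+1)}$. In each fibre, this set lies in a neighbourhood of a hyperplane, of that width. For small $\eps$, we thus obtain a test of size $C\Theta e^{-\theta n+\eps n}\le e^{-\theta n/2}$.

By Proposition \ref{dec}, almost surely $\sum_wp_wg_w\to0$ uniformly on $Y$. If $\chi<\lambda-\theta$, the Birkhoff and Kingman theorems would make this sum tend to $1$ at $\hat\nu$-almost every point. Since $\theta$ is arbitrary, $\chi=\lambda$.

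(ii) Put $\delta=\eta^K$ and $\rho=\delta^{2/5}$. Call $x$ \emph{rich} at scale $\eta$ if it has more than $\delta^{-B}$ tame words of equal length and pattern. The constant $B$ is chosen below.

Suppose $\lambda=0$. Then all exponents vanish, because volume is preserved. Take $n=\lceil B'|\log\eta|\rceil$. For $\nu$-a.e.\ $x$, the tame words of length $n$ have total weight tending to $1$ as $\eta\to0$. By Proposition \ref{LD}, so do the words with at most $\eps_0n$ non-isolated times. Hence at least $\frac12\pi^{-n/2}$ tame words share a pattern. For large $B'$, the rich set therefore has $\nu$-measure tending to $1$.

We claim that, with probability at least $1-\eta$, every common invariant probability $\hat\nu$ satisfies
\begin{equation}\label{rich}
\nu(\text{rich points at scale }\eta)\le C\eta .
\end{equation}
By the Borel--Cantelli lemma, this excludes $\lambda=0$.

(iii) Fix the parameters of the other scales. Let $S$ be the set of points that are rich for some value of the remaining parameters. Let $S'\subset S$ be a maximal $\rho/2$-separated set.

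Fix $x\in S'$ and a parameter value for which it is rich. By Lemma \ref{tame}, the $3$-jets at $x$ of tame words, read in a finite atlas, lie in at most $\delta^{-C}$ boxes of side $\delta$. Given $t$, we can therefore choose $B$ so that one box contains a comb $w^0,\dots,w^t$, by Lemma \ref{comb}(a). For all parameter values, put
\[
h_l=f_{w^0}^{-1}\circ f_{w^l}.
\]
Lemma \ref{tame} gives an exponent $c_0$, depending only on $d$, with the following properties. In the chart at $x$, the map $h_l$ has $C^4$ norm at most $\eta^{-c_0}$ on $B_{\eta^{c_0}}(0)$. Its $3$-jet at $0$ differs from that of the identity by at most $E=\eta^{-c_0}\delta$. Define
\[
a_l=(b_l,L_l)=(h_l(0),\log Dh_l(0))\in\mathfrak g,\qquad |a_l|\le CE.
\]
By Lemma \ref{comb}(b), the conditional density of $a_l$, given $a_1,\dots,a_{l-1}$, is at most $C\Theta=C\delta^{-D}\eta^{-d}$.

Put $c_1=c_0D+d+2$ and $\tau=\eta^{c_1}\delta$. For a unit functional $\alpha$ on $\mathfrak g$, the probability that $|\alpha(a_l)|\le2\tau$ for all $l$ is at most
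\[
(C\tau E^{D-1}\Theta)^t\le\eta^t.
\]
Take a union over $x\in S'$ and over a net of functionals of mesh comparable to $\tau/E$. The number of events is bounded by a power of $\eta^{-1}$ that does not depend on $t$. For large $t$, with probability at least $1-\eta$, we thus have $\max_l|\alpha(a_l)|\ge\tau$ for all unit $\alpha$ and all $x\in S'$. By duality,
\begin{equation}\label{span}
\text{every $a\in\mathfrak g$ with $|a|\le1$ equals }\sum_l r_la_l\text{ for some $r_l$ with }\sum_l|r_l|\le\tau^{-1}.
\end{equation}

(iv) Rescale the chart at $x$ by $1/\rho$. For $a=(b,L)$, let $\mathcal L_a$ denote differentiation along the lift to $Y$ of the field $b+Ly$. On $|y|\le3$, the rescaled map $h_l$ differs in $C^1$ from $y\mapsto y+b_l/\rho+L_ly$ by
\[
O(E^2+E\rho+\eta^{-c_0}\rho^3).
\]
Its distance from the identity is $O(E/\rho)$. Both the displayed error and $(E/\rho)^2$ are $O(\eta^{-2c_0}\delta^{6/5})$.

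Let $\psi(y,[\xi])$ be a fixed smooth function supported in $|y|\le2$. Since $h_l$ preserves $\hat\nu$, Taylor's formula gives
\[
\Big|\int\mathcal L_{(b_l/\rho,L_l)}\psi\dd\hat\nu\Big|\le C\eta^{-2c_0}\delta^{6/5}\,\nu(B_{4\rho}(x)).
\]
Apply \eqref{span} to $(\rho b,L)$. Since $c_0$ and $c_1$ do not depend on $K$, we may assume $K\ge5(2c_0+c_1+1)$. Then, for $|a|\le1$,
\begin{equation}\label{infinv}
\Big|\int\mathcal L_a\psi\dd\hat\nu\Big|\le C\eta\,\nu(B_{4\rho}(x)).
\end{equation}

Let $L$ run over a basis of the symmetric matrices in $\mathrm{Lie}(G)$. For unit $\xi$, put $u_L([\xi])=-\langle L\xi,\xi\rangle$. Then
\[
W=\sum_L\mathcal L_{(0,L)}u_L=2\sum_L\big(|L\xi|^2-\langle L\xi,\xi\rangle^2\big)
\]
is bounded below by a positive constant, since these matrices have no common eigenvector. Let $\vartheta\ge0$ be a smooth cutoff supported in $|y|\le2$ and equal to $1$ on $|y|\le3/2$. As $\operatorname{tr}L=0$,
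\[
\vartheta\,\mathcal L_{(0,L)}u_L=\mathcal L_{(0,L)}(\vartheta u_L)-\sum_{j=1}^d\mathcal L_{(e_j,0)}\big(\vartheta\,(Ly)_j\,u_L\big).
\]
Summing over $L$ and using \eqref{infinv}, we get $\nu(B_\rho(x))\le C\eta\,\nu(B_{4\rho}(x))$. For $x\in S'$, the smaller balls cover $S$ and the larger balls have bounded overlap. This proves \eqref{rich}.
\end{proof}

\subsection{From $\mathcal V$ to the gap}

\begin{lemma}\label{compact}
Let $f^{(n)}\to f\in\mathcal V$ in $\D_1^m$, let $|\lambda_n|=1$, and let $u_n$ be bounded in $L^2(M^q)$. If $\|u_n\circ f_i^{(n)}-\lambda_nu_n\|_2\to0$ for all $i$, then a subsequence of $u_n$ converges in $L^2$.
\end{lemma}
\begin{proof}
Otherwise, pass to a subsequence, subtract the weak limit and normalise. We may thus assume that $u_n$ are unit vectors tending weakly to $0$. Along a further subsequence there is a microlocal defect measure \cite{Ge}. This is a probability $\mathfrak m$ on the cosphere bundle of $M^q$ such that $\langle Su_n,u_n\rangle$ tends to the $\mathfrak m$-integral of the principal symbol of $S$, for every classical pseudodifferential operator $S$ of order zero. The formula extends to norm limits of such operators.

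For a continuous metric $g$, let $\Pi_g$ be the projection onto exact $1$-forms that is orthogonal for $\int g(\cdot,\cdot)\dd\mu^q$. For a continuous vector field $V$ and a continuous $1$-form $\alpha$, put $Su=\iota_V\Pi_g(u\alpha)$. This operator depends norm-continuously on $(g,V,\alpha)\in C^0$. For smooth data, it is pseudodifferential with symbol $\xi(V)g(\xi,\alpha)/g(\xi,\xi)$.

Conjugating $S$ by a volume preserving $C^1$ diffeomorphism pulls back $(g,V,\alpha)$. Hence the conjugates of $S$ by $f_i^{(n)}$ converge in norm to its conjugate by $f_i$, whose symbol is the transformed symbol. The same holds throughout the unital algebra generated by these operators. By the Stone--Weierstrass theorem, the symbols of this algebra are dense in the continuous functions on the projectivised cotangent bundle of $M^q$.

Almost invariance of $u_n$ now shows that the image of $\mathfrak m$ on this bundle is invariant under every $f_i$. For some $j$, the invariant set $\{\xi^j\ne0\}$ has positive mass. Restricting to it and projecting to the $j$th factor gives an invariant probability on $Y$. This contradicts $f\in\mathcal V$.
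\end{proof}

Define $\U$ to be the set of $f\in\mathcal V$ that act ergodically on $(M^2,\mu^2)$.

\begin{proposition}\label{gap}
The set $\U$ is open in $\D_1^m$, and $\U\cap\D^m$ is dense in $\D^m$. For every $q$ and every compact subset of $\U$, there are $C$ and $\theta<1$ such that $\|P_q^n\|\le C\theta^n$ on the mean zero functions in $L^2(M^q)$.
\end{proposition}
\begin{proof}
(i) Let $I(f)\subset L^2(M^2)$ be the space of invariant functions. By Lemma \ref{compact}, $\dim I$ is finite and upper semicontinuous on $\mathcal V$. So $\U$ is open.

Ergodicity on $M^2$ is weak mixing of the action. It excludes nonconstant joint eigenfunctions on every $M^q$. By uniform convexity, an approximate eigenvector of $P_q$ with eigenvalue of modulus one is an approximate joint eigenvector. Lemma \ref{compact} therefore bounds $P_q-\lambda$ from below on mean zero functions, uniformly for $|\lambda|=1$ and for tuples in a compact subset of $\U$. Since $P_q$ is a contraction, its resolvent is uniformly bounded outside a disc of radius $\theta<1$. Cauchy's formula gives the decay.

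(ii) Take a nonempty open subset of $\mathcal V\cap\D^m$, and a tuple in it that minimises $\dim I$. There are a neighbourhood $\mathcal O$ of this tuple and a constant $C_0$ such that, for all $f\in\mathcal O$,
\begin{equation}\label{poinc}
\dist(u,I(f))\le C_0\max_i\|u\circ f_i-u\|_2 .
\end{equation}
Otherwise, Lemma \ref{compact} would produce more than $\dim I$ orthonormal invariant functions at the minimiser.

Fix an integer $J>8C_0^2$. By Lemma \ref{cyclic} and truncation, there is $f\in\mathcal O$ for which no point is fixed by two noncommuting elements of length at most $J+2$. We show that every $u\in I(f)$ is constant.

Let $x\in M$. Nontrivial powers of different generators have no commuting conjugates. So, after exchanging the indices $1$ and $2$ if necessary, neither $x$ nor $f_2x$ is $f_1$-periodic with period less than $J$. Choose a ball $B$ around $x$ whose first $J$ iterates under $f_1$ are disjoint, and such that the same holds for $f_2B$.

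Let $\varphi\in\D$ be supported in $B$ and close to the identity. Let $f'$ be obtained from $f$ by replacing $f_2$ with $f_2\circ\varphi$. Let $v$ be the component of $u$ orthogonal to $I(f')$, and put $h=u\circ\varphi-u$. Then
\[
v\circ f_1=v,\qquad v\circ f_2\circ\varphi-v=h,\qquad \|v\|_2\le C_0\|h\|_2,
\]
where the last bound is \eqref{poinc}. The function $h$ is supported in $F=(B\times M)\cup(M\times B)$. The first $J$ iterates of $F$ under $f_1$ cover each point at most twice, and so do those of $f_2F$. Thus
\[
\|h\|_2\le\|\mathbf 1_Fv\|_2+\|\mathbf 1_{f_2F}v\|_2\le2\sqrt{2/J}\,C_0\|h\|_2 ,
\]
which forces $h=0$.

Local translations extend to such maps $\varphi$. Hence $u$ is almost everywhere locally constant off the diagonal. Since $d\ge2$, the complement of the diagonal is connected, so $u$ is constant. Density of $\U$ now follows from Proposition \ref{noinv}.
\end{proof}

\section{Proof of equidistribution}\label{mainproof}

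\begin{proof}[Proof of Theorem \ref{main}]
Take $f^0\in\U\cap\D^m$, and choose $\eta_0$ so small that all perturbations lie in $\U$. They form a compact set, so Proposition \ref{gap} applies uniformly to them. Fix $q$.

(i) We first show that the walk reaches almost full dimension. In Section \ref{decsec}, choose $\eps$ so small that $\Theta^{q/2}\le\theta^{-n/4}$ for large $n$. Let $c$ be given by Proposition \ref{dec}. Put $\delta=e^{-c_2n}$, where $c_2>0$ is so small that
\[
\delta^{qd}\ge\max(e^{-cn},\theta^{n/4}).
\]
Take a partition of unity $(\psi_y)$ on $M^q$ whose members are $C/\delta$-Lipschitz, have supports of diameter at most $\delta$, and have integrals comparable to $\delta^{qd}$.

For each $y$, let $g_w=\psi_y\circ f_w$ and $g'_v=\psi_y\circ f_v$. If $j\ge n/2$ and $\rho\le\Theta^q$ is a probability density, then
\[
\int P_q^j\psi_y\;\rho\dd\mu^q\le\int\psi_y\dd\mu^q+C\theta^{n/2}\Theta^{q/2}\le C\delta^{qd}.
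\]
So these are tests of size $C\delta^{qd}$. Given $\eps'>0$, Proposition \ref{dec} shows that almost surely, for large $n$,
\begin{equation}\label{dim}
P_q^n\psi_y(\bx)\le Ce^{\eps'n}\delta^{qd}\qquad\text{for all $y$, whenever }\Delta(\bx)\ge e^{-\eps n/2}.
\end{equation}

(ii) Write a large integer $N$ as $n+n'$, where $c_2n/(4\Lambda)\le n'\le c_2n/(2\Lambda)$. Let $\Phi$ have mean zero and $\|\Phi\|_{\Lip}\le1$. The function $\Psi=P_q^{n'}\Phi$ is $\delta^{-1/2}$-Lipschitz, and $\|\Psi\|_1\le C\theta^{n'}$. By \eqref{dim},
\[
|P_q^N\Phi(\bx)|\le\sum_yP_q^n\psi_y(\bx)\sup_{\operatorname{supp}\psi_y}|\Psi|\le Ce^{\eps'n}\big(\theta^{n'}+\delta^{1/2}\big).
\]
For small $\eps'$, this is exponentially small. If $\Delta(\bx)<e^{-\eps n/2}$, then \eqref{EE} holds trivially once $\gamma\le\eps/4$. Intersecting over $q$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
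Fix $q$, $j$ and a Lipschitz function $\Phi$. Consider the tuples for which, for some $n$,
\[
\Big|P_q^n\Phi-\int\Phi\dd\mu^q\Big|<1/j\quad\text{on }\{\Delta\ge1/j\}.
\]
This set is $C^0$ open. It contains almost all the perturbations of Theorem \ref{main}, and hence their sufficiently long smooth truncations. So it is dense in every $\D_r^m$, including $r=\infty$.

Intersect these sets over $q$, $j$ and a countable uniformly dense family of functions $\Phi$. Integrating against a stationary measure and letting $j\to\infty$ gives uniqueness. Taking $\Phi$ close to a bump function gives density of orbits. For $q=1$, the supremum norm of $P^n\phi-\int\phi\dd\mu$ is non-increasing, which gives the last assertion.
\end{proof}

\section{Proofs of the quenched theorems}\label{qproof}

From now on the tuple is fixed, and $\E$ denotes expectation in $\omega$.

\begin{proof}[Proof of Theorem \ref{clt}]
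(i) For Lipschitz $\phi$ of mean zero, \eqref{EE} and finite energy give
\begin{align*}
\E\Big|\int\phi\circ T^n_\omega\dd\nu\Big|^2&=\iint P_2^n(\phi\otimes\phi)\dd\nu\dd\nu\\
&\le C\|\phi\|_{\Lip}^2\iint\min\big(1,e^{-\gamma n}/\Delta\big)\dd\nu\dd\nu\le Ce^{-\gamma'n}\|\phi\|^2_{\Lip}.
\end{align*}
Apply this to the centred members of a partition of unity at scale $e^{-\gamma''n}$, with $\gamma''$ small. Every Lipschitz function is approximated to order $e^{-\gamma''n}$ by a bounded combination of the members of this partition. Markov's inequality and the Borel--Cantelli lemma give (a).

(ii) By approximation, \eqref{EE} holds for H\"older functions with a smaller $\gamma$. So $\psi=\sum_{n\ge0}P^n\phi$ converges uniformly. It is H\"older, because its terms decay exponentially and their H\"older constants grow at most exponentially. Put $x_n=T_\omega^nx$. The ergodic sum differs by a bounded amount from the martingale
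\[
M_N(x)=\sum_{n=1}^N\big(\psi(x_n)-P\psi(x_{n-1})\big).
\]
The conditional covariance of the increments for two initial points is
\[
\Gamma(x,y)=P_2(\psi\otimes\psi)(x,y)-P\psi(x)P\psi(y).
\]
Since every $f_i$ preserves $\mu$, we have $\int\Gamma\dd\mu^2=0$ and $\int\Gamma(x,x)\dd\mu=\sigma_\phi^2$.

(iii) Choose $B$ so that $\nu^2(\Delta<N^{-B})\le C/N$. Let $\Phi$ be H\"older on $M^2$ with mean zero. If $\Delta(x,y)\ge N^{-B}$, then
\begin{equation}\label{avg}
\E\Big|\frac1N\sum_{n<N}\Phi(x_n,y_n)\Big|^2\le\frac{C\log N}{N}.
\end{equation}
To see this, take $j,n\ge C\log N$. Applying \eqref{EE} to a Lipschitz cutoff gives $\P(\Delta(x_j,y_j)<1/N)\le C/N$. Outside this event, $|P_2^n\Phi(x_j,y_j)|\le1/N$. So the correlation between times $j$ and $j+n$ is $O(1/N)$, and only $O(N\log N)$ other terms remain.

For real $a,b$, let $v_N$ be the sum of the conditional variances of the increments of $aM_N(x)+bM_N(y)$. The increments are bounded. A Taylor expansion at each step therefore gives
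\[
\E\exp\Big(i\,\frac{aM_N(x)+bM_N(y)}{\sqrt N}+\frac{v_N}{2N}\Big)=1+O(N^{-1/2}).
\]
By \eqref{avg}, $v_N/N$ is within $O(N^{-1/3})$ of $(a^2+b^2)\sigma_\phi^2$ in $L^1$. Taking $b=0$ and $b=-a$, and integrating against $\nu^2$, we obtain
\[
\E\Big|\int e^{iaM_N/\sqrt N}\dd\nu-e^{-a^2\sigma_\phi^2/2}\Big|^2\le C_aN^{-1/3}.
\]

(iv) This bound is summable along $N_j=j^4$. By Fubini's theorem, for almost every $\omega$ the characteristic functions converge along $N_j$ for almost every $a$. This implies convergence in law along $N_j$.

The Doob and Burkholder inequalities give
\[
\E\int N_j^{-2}\max_{N_j\le N\le N_{j+1}}|M_N-M_{N_j}|^4\dd\nu\le Cj^{-2}.
\]
The inner integral therefore tends to zero almost surely. This extends the convergence to all $N$ and proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mem}]
Consider at most $q$ times $0=k_0<k_1<\cdots$, with largest gap $n=k_{i+1}-k_i$. Put
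\[
\mathcal E=\int\prod_j\phi_j\circ T_\omega^{k_j}\dd\mu-\int\prod_{j\le i}\phi_j\circ T_\omega^{k_j}\dd\mu\int\prod_{j>i}\phi_j\circ T_\omega^{k_j}\dd\mu .
\]
Condition on the letters outside this gap. By invertibility, $\mathcal E=\int F\cdot F'\circ T^n_{\sigma^{k_i}\omega}\dd\mu$ for fixed bounded functions $F,F'$ of mean zero. Its conditional second moment is $\langle F\otimes F,P_2^n(F'\otimes F')\rangle$. Proposition \ref{gap} gives
\[
\E|\mathcal E|\le C\theta^{n/2}\prod_j\|\phi_j\|_\infty.
\]

Let $\mathcal E_n(\omega)$ be the supremum of $|\mathcal E|$ over all such times with largest gap $n$, and over all $\|\phi_j\|_{C^\kappa}\le1$. Approximate the observables by step functions on $O(\delta^{-d})$ sets of diameter $\delta$. For a suitable exponentially small $\delta$, this gives
\[
\E\,\mathcal E_n\le Cn^q\big(\delta^\kappa+\delta^{-dq}\theta^{n/2}\big)\le Ce^{-2\gamma n}.
\]
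Let $N^*$ be the least positive integer such that $\mathcal E_n\le e^{-\gamma n}/q$ for all $n\ge N^*$. Markov's inequality gives the tail bound.

Now split a correlation at its largest gap, and repeat in each resulting block. A block that starts at $k_j$ and contains at least two times has largest gap at least $k_{j+1}-k_j\ge N^*(\sigma^{k_j}\omega)$. So each of the $q-1$ splittings costs at most $e^{-\gamma\min_j(k_{j+1}-k_j)}/q$, times the product of the norms. This proves the mixing estimate.

Finally, apply the count in \eqref{conj} with $x=y$, and integrate over $x$. It gives
\[
\mu(\mathrm{Fix}\,f_u)\le(8n+1)^2\pi^{n-|u|}
\]
for all large $n$. The right side tends to zero.
\end{proof}

\end{document}
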